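# Drift and Meander of Spiral Waves over Long Times

Claude

*Autonomous unpublished manuscript*

## Abstract

The equations of motion of a drifting, meandering spiral wave have been derived by formal perturbation methods. We prove them for linearly stable Archimedean spirals, which have no spectral gap. The error is uniformly quadratic in the perturbation size $\epsilon$, over times far longer than the drift time $1/\epsilon$. For every small $\kappa>0$ the equations hold:

- up to time $\epsilon^{\kappa-2}$ for an arbitrary bounded perturbation;
- up to any power of $1/\epsilon$ for a spatially uniform perturbation;
- up to time $\exp(\epsilon^{\kappa-1/2})$ for an arbitrary bounded perturbation, if the dispersion relation is convex.

The spiral keeps its shape throughout these times, and for this conclusion the exponent $1/2$ is optimal. As an application we prove frequency locking of the meander.

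## 1. Introduction

Spiral waves appear in chemical reactions, in colonies of cells and in heart muscle. A weak external influence makes a spiral drift, and the drift velocity is predicted by integrating the perturbation against the *response functions*. Foulkes [1] extended this prediction from rigidly rotating to meandering spirals.

We ask how long the prediction remains true. The difficulty lies far from the core. There the perturbation keeps acting on the emitted waves, whose phase has no restoring force, and we must show that they do not break up.

The paper is arranged as follows.

- **Section 2** reviews earlier work.
- **Section 3** formulates the problem, states the main theorem and develops a maximum principle for the phase.
- **Section 4** proves the theorem.
- **Section 5** gives examples that limit the time of validity.
- **Section 6** treats frequency locking.
- **Section 7** lists conclusions and open questions.

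## 2. Literature Review

### 2.1 Drift and meander

The drift theory for rigid rotation is due to Keener [2] and to Biktashev and Holden [3]. Foulkes [1] combined it with symmetry reduction and Floquet theory. His derivation expands the correction in eigenfunctions and assumes that all non-critical ones decay. Dierckx et al. [4, 5] developed the formal theory for meander further, including phase locking. Equation (3) below is the law of these papers, in the centre frame of [5].

The rigorous reductions of Sandstede, Scheel and Wulff [6] and of LeBlanc and Wulff [7] assume a spectral gap. Archimedean spirals have none, because their essential spectrum touches the imaginary axis. For rigid rotation, Sandstede and Scheel [8] showed that an exponential weight moves this spectrum to the left and that the response functions decay exponentially. The weighted norm does not control the nonlinearity, however. We know of no published proof of the drift law for such spirals on the time scales considered here.

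### 2.2 Wave trains and phase equations

Slow modulations of wave trains are described by a viscous Hamilton–Jacobi equation [9]. Stability of unforced wave trains under non-localised perturbations is proved in [10, 11]. Lemma 3.2 below is a weak form of the Green's function bounds in [10].

We borrow three further ideas:

- regularity by compactness, from Avellaneda and Lin [12];
- gradient bounds by concave two-point barriers, from Kruzhkov and from Ishii and Lions [13];
- the discovery by Khanin, Khmelev and Sobolevskii [14] that bounded forcing can make velocities in a convex Hamilton–Jacobi equation grow logarithmically. This lies behind Sections 4.4 and 5.

Reaction-diffusion systems have no comparison principle. Our main tool, Lemma 3.3, supplies a substitute.

## 3. Asymptotic Theory of Drift and Meander

### 3.1 Formulation of the problem

Consider the system

$$
u_t=D\Delta u+f(u)+\epsilon h(u,\nabla u,x,t),\qquad x\in\mathbb R^2, \tag{1}
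$$

with $D$ diagonal and positive and $f$ smooth. The perturbation $h$ is measurable, satisfies $|h|\le1$, and has Lipschitz constant at most $1$ in $(u,\nabla u)$. Only a bounded range of $(u,\nabla u)$ will occur, so $h$ may be cut off outside it. We measure its spatial inhomogeneity by

$$
\mu=\epsilon\sup|h(u,q,x,t)-h(u,q,x',t)|\le2\epsilon .
$$

For resonant and electrophoretic drift, $\mu=0$. Solutions are mild solutions with values in $C^1_b$, and $C^1$ norms involve spatial derivatives only. We make three hypotheses on the unperturbed system.

**(H1) Stable outgoing wave trains.** There is a solution $W(kx_1-\omega t)$ with $k>0$, $\omega\ne0$ and $W$ of minimal period $2\pi$. On $2\pi$-periodic functions of $\theta$ let

$$
\mathcal L_\xi=D\big((k\partial_\theta+i\xi_1)^2-\xi_2^2\big)+\omega\partial_\theta+f'(W),\qquad |\xi_1|\le k/2,\quad \xi_2\in\mathbb R .
$$

These operators have spectrum in the open left half-plane, except for an algebraically simple eigenvalue $0$ at $\xi=0$. That eigenvalue continues as

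$$
-ic\xi_1-d_\parallel\xi_1^2-d_\perp\xi_2^2+O(|\xi|^3),\qquad c,\ d_\parallel,\ d_\perp>0 .
$$

It follows that $W$ belongs to a smooth family $W(\cdot\,;k')$ with frequencies $\omega(k')$, and that $c=\omega'(k)$ [8, §2]. Put $\lambda=2\pi/k$. For a unit vector $\mathbf e$, the *defect* of a function $v$ at $x$ is

$$
\operatorname{def}(v;x,\mathbf e)=\min_\theta\|v(x+y)-W(\theta+k\mathbf e\cdot y)\|_{C^1(|y|\le2\lambda)} .
$$

**(H2) An Archimedean spiral.** There is a solution with $U(x,t+T_0)=U(\mathcal R_{-\beta}x,t)$, where $\mathcal R_\beta$ denotes rotation by $\beta$. Both $U$ and its angular derivative are bounded, together with all their Cartesian derivatives. Uniformly in $t$,

$$
\operatorname{def}(U(t);x,x/|x|)=O(|x|^{-1/2}) .
$$

For rigid rotation the far-field expansion of [8] gives the better rate $O(1/|x|)$. For $p=(X,\Theta,s)$, consisting of the centre, the orientation and the meander phase, put

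$$
U_p(x)=U(\mathcal R_{-\Theta}(x-X),s),\qquad \Phi_j=\partial U_p/\partial p_j .
$$

For rigid rotation, $\Theta$ is omitted throughout.

**(H3) Linear stability with a weight.** For some $\eta>0$, consider continuous functions with $e^{-\eta|x|}v\to0$ at infinity, normed by $\sup e^{-\eta|x|}|v|$. On this space take the linearised flow over one period, followed by the rotation back. Its spectrum lies in a disc of radius less than $1$, except for isolated eigenvalues whose total spectral subspace has the Goldstone modes $\Phi_j$ as a basis.

Floquet theory [15, Ch. 7] then gives projections $\sum_j\langle\Psi^j(p),\cdot\rangle\Phi_j(p)$ that commute with the linearised flow. The flow decays exponentially on their kernels, in the weighted norm centred at $X$. By symmetry this is uniform in $p$.

The *response functions* $\Psi^j$ solve the adjoint equation. Initially they are measures that integrate $e^{\eta|x-X|}$. By Gaussian bounds for the adjoint equation they are smooth, and they decay exponentially together with their derivatives.

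**Theorem 3.1.** *Assume (H1)–(H3), and fix $0<\kappa<1/10$ and $N\ge1$. Define $T$ in one of two ways:*

$$
\text{(I)}\quad T=\epsilon^\kappa(\mu+\epsilon^N)^{-2};
\qquad\qquad
\text{(II)}\quad T=\exp(\epsilon^{\kappa-1/2}),\ \text{ provided }\omega''(k)>0 .
$$

*There are $C,\epsilon_0>0$, independent of $h$, such that for $0<\epsilon<\epsilon_0$ the solution of (1) with $u(0)=U_{p(0)}$ exists on $[0,T]$. Moreover, there is a Lipschitz path $p(t)$ with the following properties on $[0,T]$.*

*(a) The spiral persists. With $r=|x-X(t)|$,*

$$
|u-U_p|+|\nabla(u-U_p)|\le C\epsilon(1+r)^2,\qquad
\operatorname{def}\Big(u;x,\frac{x-X}{r}\Big)\le\epsilon^{\kappa/8}\ \text{ for } r\ge\epsilon^{-\kappa}. \tag{2}
$$

*(b) The drift law holds. With $\mathbf e_s$ the unit vector in the $s$ direction, for almost every $t$,*

$$
\Big|(\dot p-\mathbf e_s)_j-\epsilon\big\langle\Psi^j(p),\,h(U_p,\nabla U_p,\cdot,t)\big\rangle\Big|\le C\epsilon^2 . \tag{3}
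$$

Initial data within $O(\epsilon)$ of a spiral in $C^2$ can be reached in unit time by a forcing of size $O(\epsilon)$. The times $\epsilon^{\kappa-2}$ and (II) therefore apply to such data too.

### 3.2 The local phase

Fix a smooth radial weight that is positive exactly on $|y|<2\lambda$. Consider the map

$$
(\theta,q)\mapsto W(\theta+q\cdot y;|q|)
$$

into the weighted $L^2$ space. We claim that it is an embedding for $|q|$ near $k$.

A relation between its derivatives at $q=k\mathbf e$ reads $(\theta'+q'\cdot y)W'+(q'\cdot\mathbf e)W_k=0$. Comparing $y$ with $y+\lambda\mathbf e$ gives $q'\cdot\mathbf e=0$, and then $q'=0$ and $\theta'=0$. If two waves with $|q|=k$ coincide, their wavevectors are equal or opposite. In the opposite case $W$ is even about some point, and $k^2DW''+\omega W'+f(W)=0$ gives $\omega W'=0$, which is false. In the equal case the phases agree, by minimality of the period. This proves the claim.

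When $v(x+\cdot)$ is close to this manifold, we define the *phase* $\theta(x)\in\mathbb R/2\pi\mathbb Z$ by nearest-point projection. The phase is a smooth functional of $v(x+\cdot)$. It commutes with rotations and translations, and it is exact on all the plane waves just considered.

When the equations defining the projection are differentiated, spatial derivatives can be moved onto the smooth weight and profiles. Suppose that $v_t=D\Delta v+f(v)+g$, and that the defect and $|g|$ are at most a small number $d'$. Comparison with a plane wave gives

$$
|\nabla\theta-k\mathbf e|+|\nabla^2\theta|+|\theta_t+\omega|+|v-W(\theta)|+|\nabla v-k\mathbf eW'(\theta)|\le Cd' . \tag{4}
$$

Around a point $(x_0,t_0)$ we use coordinates moving with the group velocity. We measure $t$ from $t_0$ and put

$$
y=x-x_0-ct\mathbf e,\qquad y_1=y\cdot\mathbf e,\qquad \rho=1+|y|+|t|^{1/2},\qquad Q_L=\{|y|\le L,\ -L^2\le t\le0\}.
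$$

### 3.3 The linearisation about a plane wave

Let $W^\dagger$ span the kernel of $\mathcal L_0^*$, normalised so that $W^\dagger\cdot W'$ has mean $1$. Let $\Gamma_t$ be the heat kernel of $d_\parallel\partial_1^2+d_\perp\partial_2^2$.

**Lemma 3.2.** *For $t\ge1$ and every $j$, the Green's function of the linearisation about a plane wave with wavevector $k\mathbf e$ satisfies*

$$
|G(t,y,y')-W'\,\Gamma_t(y-y')\,W^{\dagger\top}|\le C_jt^{-3/2}\big(1+|y-y'|/\sqrt t\big)^{-j}.
$$

*Here $W'$ is evaluated at the final point and $W^\dagger$ at the initial point.*

*Proof.* Regard the coefficients as $\lambda$-periodic in both directions. Then $G$ is $(2\pi)^{-2}$ times the integral, over the Brillouin zone, of $e^{i\xi\cdot(x-x')}$ times the kernel of the Bloch semigroup. Separate the critical eigenvalue by a smooth cut-off near $\xi=0$.

By (H1), parabolic smoothing and Cauchy estimates in $\xi$, the remaining kernel and all its $\xi$-derivatives are $O(e^{-c_0t})$. The integrand is periodic in $\xi$, so integration by parts bounds this contribution by $C_je^{-c_0t}(1+|x-x'|)^{-j}$. This suffices.

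In the critical part, remove the factor $e^{-ic\xi_1t}$ and substitute $\xi=\xi'/\sqrt t$. The symbol then differs from $e^{-d_\parallel\xi_1'^2-d_\perp\xi_2'^2}W'W^{\dagger\top}$ by $O(t^{-1/2}e^{-c_0|\xi'|^2})$, and the same holds for each $\xi'$-derivative. Integration by parts completes the proof. ∎

For $t\le1$ we use the usual Gaussian bound.

### 3.4 A maximum principle for the phase

The next lemma says that if two phases are ordered and touch, then they nearly coincide. The error caused by the lack of a comparison principle is smaller than any power of $1/L$.

**Lemma 3.3.** *For each $N_1\ge1$ there are $C$ and $L_0$ with the following property for $L\ge L_0$. Let $u_1,u_2$ solve $\partial_tu_i=D\Delta u_i+f(u_i)+g_i$. Suppose that both are within $L^{-3}$, in $C^1(Q_{2L})$, of one plane wave $w$ with wavevector $k\mathbf e$. Put $v=u_1-u_2$ and $Z=\|v\|_{C^1(Q_{2L})}$, and let $z$ be the small difference of their phases. Suppose that on $Q_L$*

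$$
|g_1-g_2|\le\sigma+L^{-3}(|v|+|\nabla v|),\qquad z\le\ell y_1+\sigma\rho^4,\qquad z(0,0)\ge-\sigma .
$$

*Then on $Q_{2\lambda+2}$*

$$
|z-\ell y_1|\le C\big(\sigma+|\ell|/L+ZL^{-N_1}\big).
$$

*If $\ell=0$, the same bound holds for $|v|+|\nabla v|$.*

*Proof.* Let $\mathcal P$ be the derivative of the phase functional at $w$. Differentiating the family of plane waves shows that $\mathcal PW'=1$, that $y_1W'+W_k$ solves the linearised equation, and that $\mathcal P(y_1W'+W_k)=y_1$. Put

$$
\tilde v=v-\ell(y_1W'+W_k),\qquad \sigma_1=\sigma+|\ell|/L .
$$

Then $\tilde v$ solves the linearised equation with a source bounded by $C\sigma_1+CL^{-3}(|\tilde v|+|\nabla\tilde v|)$. Also

$$
z-\ell y_1=\mathcal P\tilde v+O\big(\sigma_1+L^{-3}\sup|\tilde v|\big), \tag{5}
$$

where the supremum is over the disc used to define the phase.

Let $j=2N_1+4$, and let $\varrho_0$ be a large constant. Let $M$ be the maximum of $\varrho^{-j}\|\tilde v\|_{C^1(Q_\varrho)}$ over $\varrho_0\le\varrho\le L$, attained at $\varrho_*$. It is enough to prove $M\le C(\sigma_1+ZL^{-N_1})$. This is immediate if $\varrho_*\ge\sqrt L$ or $M\le\sigma_1$.

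Suppose that neither holds. Divide $\tilde v$, $\sigma_1$ and (5) by $M\varrho_*^j$. After this normalisation,

$$
\|\tilde v\|_{C^1(Q_{\varrho_*})}=1,\qquad |\tilde v|+|\nabla\tilde v|\le(1+\rho/\varrho_*)^j,\qquad\sigma_1\le\varrho_*^{-j}.
$$

Cut $\tilde v$ off between $|y|=L/2$ and $|y|=L$, and apply Duhamel's formula from time $-9\varrho_*^2$. By Lemma 3.2, on $|y|\le3\varrho_*$ the source contributes $O(\varrho_*^2(\sigma_1+L^{-3}))$. The cut-off terms contribute less than any power of $1/L$, because $\varrho_*<\sqrt L$. Hence

$$
\tilde v=aW'+O(1/\varrho_*)\qquad\text{for }|y|\le3\varrho_*,\ -4\varrho_*^2\le t\le0,
$$

where $a$ solves the heat equation with kernel $\Gamma_t$.

After parabolic rescaling by $\varrho_*$, the function $a$ and its derivatives are uniformly bounded on this set. Thus $\mathcal P\tilde v=a+O(1/\varrho_*)$. By (5) and the hypotheses, $a\le C/\varrho_*$ on $Q_{2\varrho_*}$ and $a(0,0)\ge-C/\varrho_*$.

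By the strong maximum principle, every limit of such rescaled functions as $\varrho_0\to\infty$ vanishes on $Q_2$. So $\sup_{Q_{2\varrho_*}}|\tilde v|$ is as small as we wish when $\varrho_0$ is large. The interior gradient estimate then gives $\|\tilde v\|_{C^1(Q_{\varrho_*})}<1$, a contradiction. ∎

## 4. Drift of a Meandering Spiral Wave: Proof of Theorem 3.1

### 4.1 The a priori bounds

For $t<0$ set $h=0$, $p(t)=p(0)+t\mathbf e_s$ and $u=U_{p(t)}$. Put

$$
\delta=\epsilon^{\kappa/4},\qquad d=\epsilon^{\kappa/8},\qquad R=\epsilon^{-\kappa},\qquad N_1=\lceil50N/\kappa\rceil .
$$

Let $\epsilon_1=\mu+\epsilon^N$ in case (I) and $\epsilon_1=\epsilon$ in case (II).

Write $v=u-U_p$ and define $p(t)$ by $\langle\Psi^j(p),v\rangle=0$. We assume that up to some time $t_*\le T$

$$
|v|+|\nabla v|\le K\epsilon(1+r)^2,\qquad \operatorname{def}\big(u;x,(x-X)/r\big)\le d\quad(r\ge R). \tag{6}
$$

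We will prove (6) with both right-hand sides halved. The bounds (6) control $u$ in $C^1_b$, and they make the Jacobian of the conditions defining $p$ equal to $-I+O(K\epsilon)$. Continuation then extends $u$, $p$ and (6) to $[0,T]$.

We choose large constants $R_0,K,A,K_1$ in this order, and $\epsilon$ last. Constants $C$ do not depend on $R_0$, $K$ or $K_1$ unless we say so.

### 4.2 Equations of motion

Put $F=\dot p-\mathbf e_s$. Differentiating the orthogonality conditions and using the adjoint equation gives

$$
F_j=\big\langle\Psi^j,\ \epsilon h+f(U_p+v)-f(U_p)-f'(U_p)v\big\rangle+\big\langle F\cdot\partial_p\Psi^j,\ v\big\rangle .
$$

By (6) and the decay of $\Psi^j$, we obtain $|F|\le C\epsilon$, and then (3) with constant $CK^2$.

Choose $\tau_0$ so that the linear flow over time $\tau_0$ contracts the kernel of the projection by a factor $1/4$ in the weighted norm. Compare $u(t+t')$ with the exact solution $U_{p(t)+t'\mathbf e_s}$ for $0\le t'\le\tau_0$. By (6), the quadratic terms are $O(K^2\epsilon^2)$ in the weighted norm. The forcing and the correction to $p$ are $O(\epsilon)$. Thus $\|v(t+\tau_0)\|\le\frac12\|v(t)\|+C\epsilon$. Since $v=0$ for $t\le0$, iteration and the interior gradient estimate give

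$$
|v|+|\nabla v|\le C\epsilon e^{\eta r}. \tag{7}
$$

From now on we translate the origin to $X(t)$. This adds $\dot X\cdot\nabla u$ to the forcing, which becomes

$$
g_0(u,\nabla u,t)+O(\mu), \tag{8}
$$

where $g_0$ has size and Lipschitz constant $O(\epsilon)$. The centred spiral $U_{p(t)}$ solves the unperturbed equation with error $O(\epsilon)$.

### 4.3 The phase lag

For $r\ge R_0$, both $u$ and $U_p$ have defect at most $C\min(r,R)^{-1/8}$. Call their phases $\theta(x,t)$ and $\Xi(x,p)$.

At a point with $r_0=|x_0|\ge2R_0$, take $\mathbf e=x_0/r_0$ and $L=\min(r_0,R)^{1/50}$. Integrating (4) shows that on $Q_{2L}$ each function is within

$$
C\big(\min(r_0,R)^{-1/8}+L/r_0\big)L^2\le L^{-3} \tag{9}
$$

of the plane wave having the same phase at the centre. Lemma 3.3 can therefore be used whenever two phases agree there.

Define the time lag $\psi$ by

$$
\theta(x,t)=\Xi\big(x,\ p(t)+\psi(x,t)\mathbf e_s\big),
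$$

continuously, with $\psi=0$ for $t\le0$. This is possible because $\partial_s\Xi=-\omega+O(r^{-1/2})$. We claim that

$$
|\psi|<K\epsilon r\qquad(r\ge R_0). \tag{10}
$$

For $r\le2R_0$ this follows from (7) if $K$ is large. Since $|\psi|\le Ct$, a failure of (10) has a first point $(x_0,t_0)$. At that point $r_0>2R_0$ and $\psi=\psi_0=\pm K\epsilon r_0$.

Compare $u$ with $U_{p(t)+\psi_0\mathbf e_s}$. Their phase difference is $(-\omega+O(r_0^{-1/2}))(\psi-\psi_0)$. Taking the two functions in the appropriate order, we have on $Q_L$

$$
z\le\ell(y_1+ct)+C\ell r_0^{-1/2}\rho^2,\qquad \ell=|\omega|K\epsilon .
$$

Moreover $Z\le C\min(1,K\epsilon r_0^2)$, so $ZL^{-N_1}\le C\epsilon+C\ell/r_0$. Apply Lemma 3.3 and evaluate at $(y,t)=(0,-1)$. This gives

$$
c\ell\le C\epsilon+C\ell R_0^{-1/50},
$$

which is false for large $R_0$ and $K$. This proves (10).

We can now improve the first bound in (6). For $r\le2R_0$ use (7). For $r\ge\epsilon^{-3/5}$ use the boundedness of $v$ and $\nabla v$. In between, apply Lemma 3.3 to $u$ and $U_{p(t)}$ with $\ell=0$, $\sigma=CK\epsilon r$ and a large constant $L$, fixed before $R_0$. It gives

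$$
|v|+|\nabla v|\le CK\epsilon(r+r^2L^{-N_1})\le\tfrac12K\epsilon(1+r)^2 .
$$

It remains to improve the defect. In what follows, $L=R^{1/50}$, so that $L^{-N_1}\le\epsilon_1$. Let $\vartheta$ be the polar angle and $m$ the winding number of $\theta$. The function

$$
\varphi=\theta-kr-m\vartheta
$$

has a single-valued real lift on $r\ge R$. By (4), (6) and (H2),

$$
|\nabla\varphi|\le Cd\ \text{ on } r\ge R,\qquad |\nabla\varphi|\le C\delta^2\ \text{ if in addition } r\le3R\text{ or }t\le0 . \tag{11}
$$

### 4.4 Large scales for a convex dispersion relation

This subsection is needed only in case (II). Its constants may depend on $K$.

**Lemma 4.1.** *In case (II), along any path in $r\ge R$ of length $l$, the function $\varphi(\cdot,t)$ changes by at most $C\delta^2(l+\epsilon^{-1/2})$.*

*Proof.* Fix $x$ with $r=|x|\ge1/\epsilon$, and put $\mathbf e=x/r$. The Hessian of $H(q)=\omega(|q|)$ at $k\mathbf e$ has the positive eigenvalues $\omega''(k)$ and $c/k$. Extend $H$ from a neighbourhood of $k\mathbf e$ to a function whose Hessian lies between two positive constants. Let $H^*$ be its Legendre transform. We work in a disc of radius $c_0r$ about $x$, on which $\nabla\theta$ stays in that neighbourhood.

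*Step 1: test functions.* Let $\chi$ have space-time second derivatives bounded by $\sigma$. Suppose that $\theta\le\chi$ on a cylinder $Q_L$, with equality at the centre. We claim that at the centre

$$
\chi_t+H(\nabla\chi)\le C(\sigma+\epsilon). \tag{12}
$$

Compare $u$ with the exact plane wave that has the same phase at the centre and wavevector $q=\nabla\chi=\nabla\theta$. Then $z\le(\chi_t+H(q))t+C\sigma\rho^4$. If $\chi_t+H(q)\ge0$, Lemma 3.3 applies with $\ell=0$, and evaluation at $(0,-1)$ gives (12). In the same way, touching from below gives $\chi_t+H(\nabla\chi)\ge-C(\sigma+\epsilon)$.

*Step 2: the Hopf–Lax formula.* Let $\epsilon^{-2/3}\le\tau\le c_1r$ with $c_1$ small, and put $E(\tau)=\epsilon\tau+\sqrt\tau$. For $x',x''$ in the disc of half the radius, we claim that

$$
\theta(x',t)\le\theta(x'',t-\tau)+\tau H^*\Big(\frac{x'-x''}{\tau}\Big)+CE(\tau). \tag{13}
$$

We also claim that for each $x'$ there is an $x''$, with $|x'-x''|\le C\tau$, for which the reverse inequality holds with $-CE(\tau)$.

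Let $t'\in[0,\tau]$ be the time elapsed since $t-\tau$. To prove (13), use

$$
\chi=\theta(x'',t-\tau)+(t'+\sqrt\tau)H^*\Big(\frac{\cdot-x''}{t'+\sqrt\tau}\Big)+C_1\Big(\sqrt\tau+\frac{t'E(\tau)}{\tau}\Big)
$$

on $|\cdot-x''|\le2C_2(t'+\sqrt\tau)$. Take $C_2$ and then $C_1$ large. Since $\theta$ is Lipschitz, $\chi>\theta$ wherever $t'\le\sqrt\tau$ or $|\cdot-x''|\ge C_2(t'+\sqrt\tau)$. As $L^2\ll\sqrt\tau$, the cylinder at a first contact lies in the region. There $\chi$ has second derivatives $O(\tau^{-1/2})$ and $\chi_t+H(\nabla\chi)=C_1E(\tau)/\tau$, which contradicts (12).

For the reverse inequality, take the Hopf–Lax solution whose initial datum is a Lipschitz extension of $\theta(\cdot,t-\tau)$. Subtract $(|\cdot-x'|-C_2(\tau-t'))_+$. For large $C_2$ the result is a Lipschitz subsolution almost everywhere. Mollify it in space and time at scale $\sqrt\tau$. By Jensen's inequality it remains a subsolution for $t'\ge\sqrt\tau$, and its second derivatives are $O(\tau^{-1/2})$.

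Now subtract $C_1(\sqrt\tau+t'E(\tau)/\tau)$. The resulting function lies below $\theta$ for $\sqrt\tau\le t'\le2\sqrt\tau$. It also lies below $\theta$ when $|\cdot-x'|$ exceeds a large multiple of $\tau$. Step 1 excludes a first contact. Choosing $x''$ to be a Hopf–Lax minimiser proves the second claim.

*Step 3: dyadic scales.* Let $\tau_j=2^j\epsilon^{-2/3}$ for $0\le j\le J$, where $\tau_J$ is the last term not exceeding $\min(c_1r,T/\epsilon)$. Then $J\le C\epsilon^{\kappa-1/2}$.

Use the second claim of Step 2 to choose $x_0$ from $(x,t)$ over time $\tau_0$. Then choose $x_{j+1}$ from $(x_j,t-\tau_j)$ over time $\tau_j$. Put

$$
V_j=(x-x_j)/\tau_j,\qquad I_j=\theta(x_j,t-\tau_j)+\tau_jH^*(V_j)-\theta(x,t).
$$

We have $I_0\le CE(\tau_0)$, and $I_j\ge-CE(\tau_j)$ by (13). Uniform convexity gives

$$
I_{j+1}\le I_j+CE(\tau_j)-C^{-1}\tau_j|V_{j+1}-V_j|^2 .
$$

Summing a geometric series gives $I_j\le CE(\tau_j)$. Consequently $|V_{j+1}-V_j|\le C(\sqrt\epsilon+\tau_j^{-1/4})$.

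At the largest scale, (10) and $|\psi|\le CT$ give $\theta-\Xi=O(\epsilon\tau_J)$. Apply (4) to $\Xi$, and use $|x|-|x_J|\le\tau_J\,\mathbf e\cdot V_J$. We obtain

$$
H^*(V_J)-k\mathbf e\cdot V_J+\omega\le CE(\tau_J)/\tau_J .
$$

The left-hand side is at least $C^{-1}|V_J-c\mathbf e|^2$. Therefore

$$
|V_0-c\mathbf e|\le C\big((J+1)\sqrt\epsilon+\epsilon^{1/6}\big)\le C\epsilon^\kappa .
$$

*Step 4: conclusion.* Use (13) with $x''=x_0$ and $\tau=\tau_0$, together with $\nabla H^*(c\mathbf e)=k\mathbf e$. For $|x'-x|\le\epsilon^{-1/2}$ this gives

$$
\theta(x',t)-\theta(x,t)\le k\mathbf e\cdot(x'-x)+C\epsilon^{\kappa-1/2}.
$$

Hence $\varphi(x')-\varphi(x)\le C\delta^2\epsilon^{-1/2}$.

Cut the given path into pieces of length at most $\epsilon^{-1/2}$. If both ends of a piece have $r\ge1/\epsilon$, use this estimate in both orders. Otherwise $\theta-\Xi=O(1)$ on the piece by (10), while $\Xi-kr-m\vartheta$ has gradient $O(\delta^2)$. Adding the pieces proves the lemma. ∎

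### 4.5 The wavevector in the far field

Lemma 3.3 compares solutions that are in phase, so we compare only such points. On the universal cover of $r\ge R$, call an ordered pair

$$
x=(r,\vartheta),\qquad x'=(r',\vartheta+\alpha)
$$

*aligned* if $|\theta(x')-\theta(x)|=2\pi n$ for an integer $n\ge0$. Its *gap* is $\gamma=\lambda n+r|\alpha|$. Integrating (11) along an arc and a radius gives

$$
|r'-r|\le2\lambda n+Cd\,r|\alpha|,\qquad|\varphi(x')-\varphi(x)|\le Cd\,\gamma . \tag{14}
$$

Put $R_1=\epsilon^{-3N}$, and define

$$
\Lambda'(r)=K_1\delta\log\frac{rR_1}{r+R_1},\qquad P(\gamma)=b^2-(b-\gamma)_+^2 .
$$

In case (I) take $b=2\sqrt T$ and $Y=\min(t,P(\gamma))$. In case (II) take $b=2\epsilon^{-1/2}$ and $Y=P(\gamma)$. For small $\epsilon$ and $r\ge R$,

$$
K_1\epsilon_1P'\le\delta,\qquad K_1\delta\le\Lambda'\le CK_1\delta\log(1/\epsilon),\qquad|\Lambda'''|\le2\Lambda''/r .
$$

Also $\Lambda''\ge K_1\delta/(3r)$ for $r\le2R_1$.

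**Lemma 4.2.** *If $A$ and $K_1$ are large, then for every $\iota>0$ and $0\le t\le t_*$, all aligned pairs satisfy*

$$
|\varphi(x')-\varphi(x)|<B:=Ad+\delta r|\alpha|+\Lambda(r+\lambda n)-\Lambda(r)+K_1\epsilon_1Y+\iota r . \tag{15}
$$

*Proof. Step 1: the first contact.* By (11), inequality (15) holds for $-L^2\le t\le0$. It also holds whenever both radii are at most $3R$.

For $t\ge0$, the left-hand side is at most $CT+C\delta^2\gamma$, while $B\ge\delta\gamma+\iota r$. So if (15) fails, there is a first time $t_0>0$ and a pair $(x_0,x_1)$ with equality. Call the common value $B_0$. At time $t_0$ the non-strict inequality holds for all aligned pairs, since alignment can be maintained at earlier times by moving the outer point radially.

In case (I), $\gamma\le CT/\delta\le\epsilon^{-2N}$. In case (II), Lemma 4.1 gives $\gamma\le\epsilon^{-1/2}$. In both cases, if $Y=P(\gamma)$ at the contact then $\gamma\le b/2$.

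The contact has three further properties, because otherwise some pair would violate the non-strict inequality.

- $r_0\le r_1$. Otherwise, exchanging the points lowers $B$.
- $|\alpha|\le2\pi$. Otherwise, reducing $|\alpha|$ by $2\pi$ changes $n$ by at most $|m|$ and lowers $B$, since $\delta R\gg\Lambda'$.
- $r_0\ge2R$. Otherwise $r_1>3R$, and we move $x_0$ outwards to the next aligned point, a distance $\lambda(1+O(d))$. This lowers $B$ by at least $K_1\delta\lambda/2-C\delta$, and changes $\varphi$ by only $O(\delta^2)$.

From now on we replace $Y$ by whichever of $t$ and $P$ is active at the contact. This can only increase $B$.

*Step 2: comparison with a moved copy.* Let $\ell=\partial_rB$ at the contact, and put $\varsigma=(r_1-r_0)/r_1$. Then

$$
\ell\ge\delta|\alpha|+\Lambda'(r_0+\lambda n)-\Lambda'(r_0)+\iota .
$$

By (14), $\varsigma\le2\lambda n/(r_0+\lambda n)+Cd|\alpha|$. If $r_0\le R_1$, use the lower bound on $\Lambda''$. Otherwise use $\lambda n/r_0\le\epsilon^N$. In either case

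$$
\delta\varsigma+\epsilon|\alpha|\le C\epsilon_1+C\ell/K_1 . \tag{16}
$$

Let $\mathbf e=x_0/r_0$, and consider the Euclidean motion $\mathcal Ex=\mathcal R_\alpha(x+(r_1-r_0)\mathbf e)$. It maps the cylinder at $x_0$ to the cylinder at $x_1$. By alignment and (9), $u$ and $u\circ\mathcal E$ are within $L^{-3}$ of the same plane wave. By (8), their forcings differ by at most $C(\mu+\epsilon|\alpha|)$ plus $C\epsilon$ times the difference of their values and gradients.

On $Q_L$, the radii of $x$ and $\mathcal Ex$ differ by $r_1-r_0+O(\varsigma\rho^2/r_0)$. Their angles differ by $\alpha+O(\varsigma\rho/r_0)$. Choose $\chi=\pm\varphi$ with $\chi(x_1)-\chi(x_0)=B_0$, and order the two solutions accordingly. Then

$$
\chi(\mathcal Ex)-\chi(x)=B_0+z+O(\varsigma\rho^2/r_0). \tag{17}
$$

Moving $\mathcal Ex$ radially by $O(|z|)$ aligns it with $x$, with the same $n$, and changes $\chi$ by $O(d|z|)$. Apply the non-strict form of (15) and expand $B$. In the local coordinates,

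$$
z-Cd|z|\le\ell(y_1+ct)+K_1\epsilon_1Y_t\,t+C(\delta\varsigma+\ell/r_0)\rho^4, \tag{18}
$$

where $Y_t$ is $1$ or $0$ according to the active branch.

The terms containing $t$ in (18) are non-positive. Hence Lemma 3.3 applies with $\sigma=C(\epsilon_1+\epsilon|\alpha|+\delta\varsigma+d\ell)$. By (16),

$$
|z-\ell y_1|\le C\epsilon_1+C\ell/K_1\qquad\text{on }Q_{2\lambda+2}.
$$

Evaluating (18) at $(0,-1)$ now gives

$$
c\ell+K_1\epsilon_1Y_t\le C\epsilon_1+C\ell/K_1 .
$$

For large $K_1$ this forces $Y=P(\gamma)$. It also gives

$$
\ell+\delta\varsigma+\sup_{Q_{2\lambda+2}}|z|\le C\epsilon_1 . \tag{19}
$$

*Step 3: concavity.* We choose a point $x_0^+$ near $x_0$ as follows.

- If $n\ge1$, take it on the ray through $x_0$, with its phase moved by $2\pi$ towards $\theta(x_1)$.
- If $n=0$, then (14) gives $Ad\le Cd\,\gamma$, so $r_0|\alpha|\ge2$ for large $A$. Take $x_0^+$ on the level curve of $\theta$ through $x_0$, with its angle moved by $1/r_0$ towards $x_1$. Its radius is $r_0+O(d)$.

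Let $x_1^+$ be $\mathcal Ex_0^+$, moved radially by $O(\epsilon_1)$ into alignment. By (17) and (19), $\chi(x_1^+)-\chi(x_0^+)\ge B_0-C\epsilon_1$. Add this to the equality for $(x_0,x_1)$ and regroup the four points:

$$
2B_0-C\epsilon_1\le B(x_0,x_1^+)+B(x_0^+,x_1). \tag{20}
$$

If $n\ge1$, the new pairs have indices $n\pm1$ and gaps $\gamma\pm\lambda+O(|\alpha|)$. Their $\Lambda$ terms would add up to those of $2B_0$ if $\Lambda$ were affine. The discrepancy is therefore at most $C$ times the oscillation of $\Lambda'$ on $[r_0-2\lambda,\ r_0+\lambda n+2\lambda]$, which is $O(\ell)$.

If $n=0$, the $\Lambda$ terms vanish and the gaps are $\gamma\pm1+O(\varsigma+|\alpha|)$.

In both cases, the terms $\delta r|\alpha|$ and $\iota r$ and the errors in the gaps contribute $O(\ell+\delta\varsigma)$. Finally, $P''=-2$ on the relevant interval. By (19), the right-hand side of (20) is at most

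$$
2B_0+C\epsilon_1-2\min(1,\lambda^2)K_1\epsilon_1 .
$$

This is a contradiction for large $K_1$. ∎

### 4.6 Completion of the proof

Let $\iota\to0$. Any pair can be aligned by moving one point outwards by at most $2\lambda$. So, with $C$ now depending on $A$,

$$
|\varphi(x')-\varphi(x)|\le Cd+\delta'|x'-x|\quad\text{for }|x'-x|\le L,\qquad\delta'=CK_1\delta\log(1/\epsilon)=o(d). \tag{21}
$$

For $R\le r\le2R$ the defect is $O(\delta^2)$, by (H2) and the first bound in (6).

Consider a point with $r\ge2R$, and fix a large constant $\tau$. Let $w$ be the plane wave with wavevector $k\mathbf e$ whose phase agrees with $\theta$ at $(y,t)=(0,-\tau)$. By (4) and (21), at that time

$$
|u-w|\le Cd+C\delta'|y|+C|y|^2/R\qquad(|y|\le L).
$$

For $-\tau\le t\le0$, (4) gives $|u-w|+|\nabla(u-w)|\le C_\tau d(1+|y|)^2$. The source in the linearised equation for $u-w$ is therefore at most $C\epsilon+C_\tau d^2(1+|y|)^4$.

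Apply Lemma 3.2 with the cut-off used in Lemma 3.3. On $|y|\le2\lambda+1$, $-1\le t\le0$, we get

$$
u-w=aW'+O(d\tau^{-1/2})+o(d)\qquad\text{as }\epsilon\to0 .
$$

Here $a=O(d)$ varies by only $O(d\tau^{-1/2})$, and the $O$ constants do not depend on $\tau$. Shift the phase of $w$ by $a(0,0)$ and use the interior gradient estimate. The defect is then at most $Cd\tau^{-1/2}+o(d)$, which is less than $d/2$ for large $\tau$ and small $\epsilon$.

Both bounds in (6) have been halved. This proves (2), and (3) was derived from (6) in Section 4.2. ∎

## 5. Limits on the Time of Validity: Examples

**Theorem 5.1.** *Assume (H1) and (H2). There are $C,c_0>0$ such that for every small $\epsilon$ there is a perturbation $h(x,t)$, with $|h|\le1$, having the following property. At some time $t\le\exp(C\epsilon^{-1/2})$, the solution starting from $U$ has defect at least $c_0$, in every direction, throughout a disc of radius $1/(2\epsilon)$. If $\omega$ is affine near $k$, this can be arranged by time $C\epsilon^{-2}$.*

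Thus conclusion (a) of Theorem 3.1 cannot hold with an exponent larger than $1/2$ in case (II). When $\omega$ is affine, the power $\epsilon^{-2}$ in case (I) cannot be improved either.

*Proof.* Let $\Xi$ be the phase of $U$. Let $\chi(r,t)$ be smooth, supported in $r\ge\epsilon^{-3}$ and zero at $t=0$. Define

$$
u=U+W(\Xi+\chi;\,k+\chi_r)-W(\Xi;k),
$$

and let $\epsilon h$ be its residual in the unperturbed equation. Suppose that $\chi_r$ is small and its derivatives are bounded. Then (4) and (H2) give

$$
|\epsilon h|\le C\Big(|\chi_t+\omega(k+\chi_r)-\omega(k)|+|\chi_{rr}|+|\chi_{rt}|+|\chi_{rrr}|+\epsilon^{3/2}\Big). \tag{22}
$$

Fix $k_*\ne k$ close to $k$. Choose a smooth function $S$, supported in $[-2,2]$, with $S(\xi)=\xi$ on $[-1,1]$. Choose a smooth ramp $\zeta$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For a large constant $M$, put

$$
J=\lceil M\epsilon^{-1/2}\rceil,\qquad b=\frac{k_*-k}{J},\qquad l_j=\frac{M^{J-j}}{\epsilon},\qquad V_j=\frac{\omega(k+(j+1)b)-\omega(k+jb)}{b}.
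$$

Start from $t_0=0$ and $r_0=2l_0+\epsilon^{-3}$. Let $t_{j+1}=t_j+l_j/|b|$ and $r_{j+1}=r_j+V_j(t_{j+1}-t_j)$. For $t\le t_J$ define

$$
\chi=\sum_{j<J}b\,l_j\,\zeta\Big(\frac{|b|(t-t_j)}{l_j}\Big)\,S\Big(\frac{r-r_j-V_j(t-t_j)}{l_j}\Big).
$$

We have $|V_{j+1}-V_j|\le C|b|$ and $t_J-t_{j+1}\le2l_{j+1}/|b|$. So the centres of terms $j$ and $j+1$ separate by at most $Cl_{j+1}$. For large $M$, each term is therefore supported where all earlier terms are affine.

At a point where $j$ is the last active term, the definition of the $V_i$ gives

$$
\chi_r=jb+b\zeta S',\qquad\chi_t=\omega(k)-\omega(k+jb)-V_jb\zeta S'+O(b^2).
$$

The right-hand side of (22) is then at most $C(b^2+\epsilon^{3/2})\le\epsilon$.

At time $t_J\le\exp(C\epsilon^{-1/2})$, we have $k+\chi_r=k_*$ on an annulus of width at least $2/\epsilon$. There $u$ is locally within $o(1)$ of a plane wave of wavenumber $k_*$. The embedding of Section 3.2 bounds its defect from below.

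If $\omega$ is affine, use the single term $\chi=(k_*-k)\,l\,\zeta(t/l^2)\,S((r-r_0-ct)/l)$, with $l=M/\epsilon$ and $r_0=2l+\epsilon^{-3}$. Its residual is $O(1/l+\epsilon^{3/2})$, and the wavenumber $k_*$ is reached at time $l^2$. ∎

## 6. Frequency Locking

Locking of meander to periodic forcing is known from finite-dimensional models [16]. It was sought in [1] but not detected there. We now obtain it for the full system.

Let $U$ meander with frequency $\nu=2\pi/T_0$, and take $h=\mathbf A\cos\Omega t$ with a constant vector $|\mathbf A|\le1$. By symmetry, $\langle\Psi^s(p),\mathbf A\rangle$ depends only on $s$ and is $T_0$-periodic. Write it as $\alpha(s)=\sum_n\alpha_ne^{in\nu s}$.

**Corollary 6.1.** *Assume (H1)–(H3). Fix an integer $n\ge1$ and a detuning $\Omega_1$ with $|\Omega_1|<n\nu|\alpha_n|$, and let $\Omega=n\nu+\epsilon\Omega_1$. For every $N$ and all sufficiently small $\epsilon$,*

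$$
|n\nu(s(t)-s(0))-\Omega t|\le2\pi+1\qquad(0\le t\le\epsilon^{-N}).
$$

*Proof.* Here $\mu=0$, so case (I) gives (3) on the whole interval. The phase difference $\phi=n\nu s-\Omega t$ satisfies

$$
\dot\phi=\epsilon\big(n\nu\,\alpha(s)\cos(n\nu s-\phi)-\Omega_1\big)+O(\epsilon^2),\qquad\dot s=1+O(\epsilon).
$$

Write the bracket as its mean over $s$ plus $\partial_sG(s,\phi)$, with $G$ smooth and periodic. Then $\tilde\phi=\phi-\epsilon G$ satisfies

$$
\dot{\tilde\phi}=\epsilon\big(n\nu|\alpha_n|\cos(\tilde\phi+\arg\alpha_n)-\Omega_1\big)+O(\epsilon^2).
$$

The right-hand side is positive where the cosine equals $1$, and negative where it equals $-1$. Hence $\tilde\phi$ cannot move by more than $2\pi$ in either direction. ∎

## 7. Conclusions & Further Work

Under (H1)–(H3) we have shown the following.

- The drift equations of rigidly rotating and meandering Archimedean spirals hold with error $O(\epsilon^2)$. They hold up to time $\epsilon^{\kappa-2}$ for every bounded perturbation, and beyond every power of $1/\epsilon$ for resonant and electrophoretic drift.
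- If $\omega''(k)>0$, they hold for every bounded perturbation up to time $\exp(\epsilon^{\kappa-1/2})$. This condition is automatic for outgoing waves with $\omega=\omega_0+\omega_2k^2$, as in the complex Ginzburg–Landau equation.
- The exponent $1/2$ is optimal for persistence of the spiral's shape.
- Meander locks to uniform periodic forcing, inside the first-order tongues, for longer than any power of $1/\epsilon$.

Several questions are not settled here.

- Existence and linear stability of the spiral are hypotheses, which we have not verified for particular kinetics. Our setting excludes non-diffusing components and resonant meander along a straight line.
- Theorem 5.1 damages the far field, not the core. The drift law (3) alone may last longer.
- We do not know whether the lifetime is exponentially long when $\omega''(k)<0$, or infinite when $\mu=0$.
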